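\documentclass[12pt,reqno]{amsart}
\usepackage{a4,amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\let\Re\undefined \let\Im\undefined
\DeclareMathOperator{\Re}{Re}
\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\epsilon}
\newcommand{\cK}{\mathcal K}
\newcommand{\cI}{\mathcal I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\trho}{\widetilde\rho}
\newcommand{\tH}{\widetilde H}
\newcommand{\nsc}{n_{\rm sc}}

\begin{document}

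\title[Poisson statistics for random band matrices]{The density of states and Poisson statistics for random band matrices in the whole localized regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $d=1$ real symmetric random band matrices of size $2N+1$ and growing width $2L+1$. We prove that the local eigenvalue statistics at every bulk energy converge to a Poisson point process, with intensity given by the semicircle law, as soon as $L^2/N\to0$. This is the conjectured range, with no logarithmic loss. The entries are centered, with finite moments and a mildly regular density that may have compact support. The result extends the fixed-width theorem of Brodie and Hislop. For growing width, the best previous result, due to Fan and Zou, concerns a Gaussian block model with $L^2\log N/N\to0$. We also prove exponential localization on the scale $L^2$ and a pointwise semicircle law for the density of states. The main new components are a fractional moment inequality with no polynomial prefactor and a method for cutting the matrix inside an absorbing layer.
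\end{abstract}

\maketitle
\tableofcontents

\section{The problem and the results}\label{sec:intro}

Let $L\ge1$ be an integer and put $W=2L+1$. For a finite interval $\Lambda\subset\Z$, the random band matrix (RBM) $H_\Lambda$ has the entries
\begin{equation}\label{eq:model}
\langle e_x,H_\Lambda e_y\rangle=\begin{cases}W^{-1/2}v_{xy},&|x-y|\le L,\\ 0,&|x-y|>L,\end{cases}\qquad x,y\in\Lambda,
\end{equation}
where the real variables $v_{xy}=v_{yx}$ are independent and identically distributed (iid) for $x\le y$. We write $H_L^N=H_{[-N,N]}$. According to the predictions of \cite{cmi,fm}, bulk eigenvectors are localized on the scale $L^2$, and the local eigenvalue statistics are Poissonian when $L^2/N\to0$. Brodie and Hislop \cite{bh} proved Poisson statistics for \eqref{eq:model} with $L$ fixed. Here we treat the rest of the predicted range.

On the delocalized side, Yau and Yin \cite{yy} and Erd\H os and Riabov \cite{er} obtained Wigner--Dyson statistics for periodic RBM with $W\ge N^{1/2+\delta}$. On the localized side, eigenvector localization for Gaussian models was proved for $W\ll N^{1/8}$ by Schenker \cite{schenker}, for $W\ll N^{1/7}$ in \cite{psss}, and for $W\ll N^{1/4}$ in \cite{cs,cpss}. Drogin \cite{drogin} reached the scale $W^2$, up to a prefactor $W^C$. He treats block tridiagonal matrices with full off-diagonal blocks and a positive density $\rho$ with $(\log\rho)''$ bounded. Among his open questions are entries with bounded support and the model \eqref{eq:model}, whose off-diagonal blocks are triangular.

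For the eigenvalues, Hislop and Krishna \cite{hk} found Poisson limit points of the counting variables at almost every bulk energy, for Gaussian entries and $W=N^\alpha$ with $\alpha<1/7$. The closest work is that of Fan and Zou \cite{fz}. They prove Poisson statistics for a real Gaussian block model when $W^2\log N/N\to0$, and they announce extensions to other variance profiles. For a complex Gaussian block model, Ghosal and Remy \cite{gr} construct the limit process for $N/W^2\to\tau\in(0,\infty)$ and show that it becomes Poisson when $\tau\to\infty$ afterwards. As they point out, this does not give convergence along an arbitrary sequence with $N/W^2\to\infty$.

\subsection{The main results for RBM of growing width}

We make the following assumption throughout.

\medskip
\noindent\textbf{Assumption A:} \textit{The variables $v_{xy}$ have a common density $\rho$ satisfying
\begin{enumerate}
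\item moments: the mean is $0$, the variance is $1$, and all moments are finite;
\item regularity: $\rho$ is absolutely continuous, and its score $\sigma=\rho'/\rho$ satisfies $\int_{\{\rho>0\}}|\sigma|^p\rho<\infty$ for $1\le p<2$.
\end{enumerate}}
\medskip

Condition (2) is weaker than the regularity required in \cite{bh}, since it holds whenever $\rho',\rho''\in L^1(\R)$. Indeed, the derivative of $(\rho'-t\rho)_+$ then has integral zero, so
\[
t^2\,\P\{\sigma>t\}\le t\int_{\{\rho'>t\rho\}}\rho'=\int_{\{\rho'>t\rho\}}\rho''\le\|\rho''\|_1\qquad(t>0),
\]
and similarly for $-\sigma$. In particular, every normalized $C^2$ density of compact support is allowed. Condition (2) gives $\rho'\in L^1\cap L^{3/2}$, so $\rho$ is bounded and $\frac13$-H\"older continuous.

Let $G_\Lambda(z)=(H_\Lambda-z)^{-1}$ and let $E_j$ be the eigenvalues of $H_\Lambda$. The density of states (DOS) function $n_\Lambda$ is the density of $|\Lambda|^{-1}\E\sum_j\delta_{E_j}$; it is continuous by Lemma \ref{lem:shift}. Put $\nsc(E)=\frac1{2\pi}\sqrt{4-E^2}$.

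\begin{theorem}\label{thm:main}
Let Assumption A hold, and let $L=L(N)\to\infty$ with $L^2/N\to0$. For every $E_0\in(-2,2)$, the point process
\[
\sum_j\delta_{(2N+1)(E_j-E_0)}
\]
formed from the eigenvalues of $H_L^N$ converges in distribution, in the vague topology, to the Poisson point process with intensity measure $\nsc(E_0)\,d\lambda$.
\end{theorem}

The proof uses the next two theorems. In both, Assumption A is in force, $\cK\subset(-2,2)$ is a compact interval, and $L$ is sufficiently large depending on $\rho$ and $\cK$.

\begin{theorem}\label{thm:dos}
There is $C=C(\rho,\cK)$ such that, whenever $|\Lambda|\ge W^2$,
\[
\sup_{E\in\cK}|n_\Lambda(E)-\nsc(E)|\le CW^{-1/200}.
\]
\end{theorem}

\begin{theorem}\label{thm:loc}
Let $s=1/260$. There is $c=c(\rho,\cK)>0$ such that, for all intervals $\Lambda$, all $x,y\in\Lambda$, and all $z$ with $\Re z\in\cK$ and $0\le\Im z\le1$,
\[
\E\{|G_\Lambda(z)_{xy}|^s\}\le We^{-c|x-y|/W^2}.
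\]
\end{theorem}

\subsection{Periodic RBM and the role of the hypotheses}

Theorems \ref{thm:main} and \ref{thm:dos} also hold for the periodic matrix, in which $|x-y|$ is the distance on a discrete circle; see section \ref{subsec:periodic}. For that matrix, \cite{er} shows that the exponent $2$ cannot be improved.

Some regularity of the entries is needed to cover the whole range. If $\P\{v_{xy}=0\}>0$ and $L=o(\log N)$, then the number of zero rows tends to infinity, and Theorem \ref{thm:main} fails at $E_0=0$. We do not claim that Assumption A is optimal. We prove nothing for $|E_0|\ge2$ or for $L^2\asymp N$.

\subsection{Contents of the paper}

Section \ref{sec:fund} collects the local bounds and a comparison of $\rho$ with a mixture of Gaussians. Section \ref{sec:fm} contains the main inequality for such mixtures. It follows the strategy of \cite{schenker}, which derives decay from fluctuations and an a priori bound. The two-sided deformation comes from \cite{cpss}. Deforming along a single solution, and multiplying the gains of conditionally independent blocks, are ideas of \cite{drogin}. What is new is a deformation that preserves the band \eqref{eq:model}, in coordinates reminiscent of \cite{ks}, and a formulation that applies to traces and loses no power of $W$.

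Theorem \ref{thm:loc} is proved in section \ref{sec:loc} and Theorem \ref{thm:dos} in section \ref{sec:dos}. As in \cite{fz}, the DOS is controlled by combining its smoothness in the energy with the local law of \cite{er}. Section \ref{sec:les} proves Theorem \ref{thm:main} within Minami's scheme \cite{minami}. The usual resolvent expansion across a cut loses a power of $W$, which forces $N\gg W^2\log W$. Proposition \ref{prop:cut} avoids this loss. Two elementary lemmas are in the appendix.

Throughout, $W$ is large. Constants $C,c>0$ may depend on the densities, on $\cK$, and on other fixed parameters, but not on $W$ or $\Lambda$. An event holds \emph{with overwhelming probability} if its complement has probability at most $C_DW^{-D}$ for every $D$. We write $P_A$ for the coordinate projection onto $A$, $M_{AB}$ for a block of a matrix $M$, and $\pi_z$ for the harmonic measure of $\C^+$ at $z$. We fix
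\begin{equation}\label{eq:scales}
\eps=\tfrac1{100},\qquad \eta_1=W^{-2+6\eps},\qquad \ell=\lfloor W^{2-2\eps}\rfloor .
\end{equation}
The \emph{interior} of $\Lambda$ is $\Lambda^\circ=\{x:[x-\ell,x+\ell]\subset\Lambda\}$. We call $\Lambda$ \emph{short} if $W^2\le|\Lambda|\le W^{2+3\eps}$, and \emph{long} if $|\Lambda|>W^{2+3\eps}$.

\section{Fundamentals: Averaging, local bounds, and comparison}\label{sec:fund}

A \emph{Gaussian mixture} is a density $\trho$ of mean $0$ and variance $1$ that is the convolution of a finitely supported measure with a centered Gaussian of variance $\tau>0$. Its score $\widetilde\sigma(v)$ differs from $-v/\tau$ by a bounded function. Hence $\trho$ satisfies Assumption A, even with $p=2$. Since $\log\trho(v)+v^2/2\tau$ is convex,
\begin{equation}\label{eq:convex}
\log\trho(v')\ge\log\trho(v)+\widetilde\sigma(v)(v'-v)-(v'-v)^2/2\tau .
\end{equation}
In this section $H$ is a matrix of the form \eqref{eq:model} whose independent variables each have density $\rho$ or $\trho$, and $G$ is its resolvent.

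\subsection{Spectral averaging and Minami estimates}

We use the standard bound \cite{am}, \cite[Proposition 2.1]{bh}
\begin{equation}\label{eq:apriori}
\E\{|G(z)_{xy}|^{1/2}\}\le CW^{1/4}\qquad(\Im z\ge0).
\end{equation}
It requires averaging only over $v_{xx}$ and $v_{yy}$, and a deterministic real symmetric matrix may be added to $H$. Summing over entries and using Jensen's inequality gives
\begin{equation}\label{eq:block}
\E\{\|G(z)_{AB}\|^{s}\}\le W^{5s}\qquad(|A|,|B|\le L,\ 0<s\le\tfrac12),
\end{equation}
where only the diagonal entries in $A\cup B$ are averaged.

Let $\cN(I)$ be the number of eigenvalues in an interval $I$. For $|\Lambda|\ge W$,
\begin{equation}\label{eq:minami}
\E\{\cN(I)(\cN(I)-1)\}\le
\begin{cases}CW(|\Lambda||I|)^2&\text{in general},\\ C(|\Lambda||I|)^2&\text{if all densities are }\trho.\end{cases}
\end{equation}
The first line is Minami's estimate \cite{minami}, \cite[Proposition 2.2]{bh}. The second is \cite[Theorem 3]{psss}, which gives this bound for any deterministic symmetric matrix plus a direct sum of independent normalized GOE blocks. A fixed multiple of such a sum, with block sizes between $L/2$ and $L+1$, can be split off from the Gaussian part of $H$.

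\subsection{Shifts of the energy and a Wegner estimate}

For $B\subset\Lambda$, let $S_B$ be the sum of the scores of the variables $v_{xx}$, $x\in B$. The summands are independent and centered. By the von Bahr--Esseen inequality,
\begin{equation}\label{eq:score}
\|S_B\|_{L^p}\le C_p|B|^{1/p}\qquad(1\le p<2),
\end{equation}
and $p=2$ is allowed if these variables have density $\trho$. The product density belongs to the Sobolev space $W^{1,1}$, so its translates are differentiable in $L^1$. Thus, for bounded measurable $\Phi$,
\begin{equation}\label{eq:shift}
\frac d{dt}\E\{\Phi(H-tP_B)\}=\sqrt W\,\E\{S_B\,\Phi(H-tP_B)\}.
\end{equation}

\begin{lemma}\label{lem:shift}
Let $E_j$ be the eigenvalues of $H+V$, with $V$ deterministic and real symmetric. Let $\theta_j\in[0,1]$ be functions of $H$ that are invariant under $H\mapsto H-t$. Then $\E\sum_j\theta_j\delta_{E_j}$ has a continuous density $\nu$, and for $E,E'$ in an interval $I$,
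\begin{equation}\label{eq:osc}
|\nu(E)-\nu(E')|\le\sqrt W\,\E\Big\{|S_\Lambda|\sum_j\theta_j1_I(E_j)\Big\}.
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{eq:shift} at $t=0$ to $\Phi=\sum_j\theta_jf(E_j)$, with $f\in C_c^\infty$ and $B=\Lambda$. The distributional derivative of our measure is then $\sqrt W\,\E\{S_\Lambda\sum_j\theta_j\delta_{E_j}\}$. This is a finite signed measure. It has no atoms, because a given energy is almost surely not an eigenvalue.
\end{proof}

Averaging over the diagonal alone gives a Wegner constant of order $\sqrt W$. We need the following improvement.

\begin{prop}\label{prop:wegner}
Let $\Gamma\ge0$ be a deterministic diagonal matrix, $\Im z>0$, and $A\subset\Lambda$ an interval. Then, averaging only over the entries in $A\times A$,
\[
\E\{\tr P_A\Im(H-i\Gamma-z)^{-1}\}\le CW^{\eps}(|A|+W).
\]
The factor $W^\eps$ may be omitted if the $v_{xx}$, $x\in A$, have density $\trho$.
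\end{prop}

\begin{proof}
1. It suffices to treat an interval $Q$ with $|Q|\le L$, so that $H_{QQ}$ is a full matrix. By the Schur complement formula, the $Q$-block of the resolvent is $(H_{QQ}+V_1-iV_2-z)^{-1}$. Here $V_1$ and $V_2\ge0$ are real symmetric and independent of $H_{QQ}$. The function $t\mapsto(H_{QQ}+V_1-tV_2-z)^{-1}$ is bounded and analytic in $\C^+$, so its value at $i$ is the $\pi_i$-average of its values at real $t$. It is therefore enough to bound the mean eigenvalue density $\nu$ of $Y=H_{QQ}+V$, uniformly in the real symmetric matrix $V$.

\noindent 2. Let $\eta=1/W$, and let $\cN$ count the eigenvalues of $Y$ in $I=[E-\eta,E+\eta]$. We bound its moments by the argument of \cite{esy}. Let $y_x$ be column $x$ of $Y$ without its diagonal entry. Let $\Pi_x$ be the spectral projection onto $I$ of the minor without row and column $x$. By the Schur formula, $|(Y-E-i\eta)^{-1}_{xx}|\le2\eta\|\Pi_xy_x\|^{-2}$. Hence
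\[
\cN\le2\eta\Im\tr(Y-E-i\eta)^{-1}\le\frac4W\sum_{x\in Q}\|\Pi_x\sqrt Wy_x\|^{-2}.
\]
Fix an integer $q\ge1$. If $\cN>2q+1$, then every $\Pi_x$ has rank at least $2q+1$, by interlacing. The vector $\sqrt Wy_x$ is independent of $\Pi_x$ and has independent coordinates with bounded densities. By \cite[Theorem 1.1]{rv}, its projection onto any fixed subspace of dimension $2q+1$ has density at most $C^{2q+1}$. So the norm of this projection has a bounded moment of order $-2q$. Jensen's inequality gives $\E\cN^q\le C_q$.

\noindent 3. By \eqref{eq:osc}, H\"older's inequality, and \eqref{eq:score},
\[
\nu(E)\le|I|^{-1}\E\cN+\sqrt W\,\E\{|S_Q|\cN\}\le C_pW^{1/2+1/p}.
\]
Take $1/p=1/2+\eps$ in general, and $p=2$ for $\trho$.
\end{proof}

\subsection{The local law}

Let $m(z)$ be the Stieltjes transform of $\nsc$; it satisfies $|m|\le1$. We quote the one-resolvent case of the isotropic local law of \cite[Section 3]{er}, for the variance profile of \eqref{eq:model}. The profile has compact support, so the decay exponent $D$ is arbitrary.

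\begin{theorem}[\cite{er}]\label{thm:er}
Let $\widehat H$ be the periodic version of \eqref{eq:model} on $n\ge W$ sites, with iid variables satisfying condition (1) of Assumption A. Fix $\delta,\delta',D>0$. Suppose that $W^2\ge n^{1+\delta}$, $\Re z\in\cK$, and $n^{-1+\delta}\le\eta=\Im z\le1$. Put $\ell_\eta=\min(n,W/\sqrt\eta)$. With overwhelming probability, for all $x,y$,
\[
|(\widehat H-z)^{-1}_{xy}-m(z)\delta_{xy}|^2\le\frac{W^{\delta'}}{\ell_\eta\eta}\Big(1+\frac{\dist(x,y)}{\ell_\eta}\Big)^{-D}.
\]
\end{theorem}

\begin{corollary}\label{cor:local}
Let $E\in\cK$, $z_1=E+i\eta_1$, and $D>0$. The following hold with overwhelming probability.
\begin{enumerate}
\item[(i)] Let $B=[x_0-\ell,x_0+\ell]\subset\Lambda$, and suppose the variables in $B\times B$ are iid. For each $x$ with $|x-x_0|\le L$ there is a vector $\phi_x$ supported in $B$ with
\[
\|\phi_x-m(z_1)e_x\|_\infty\le W^{-\eps},\qquad\|(H-z_1)\phi_x-e_x\|\le W^{-D}.
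\]
\item[(ii)] Let $\Lambda$ be short and all variables iid. For all $x,y\in\Lambda^\circ$ and $0<\eta\le\eta_1$,
\[
|G(z_1)_{xy}-m(z_1)\delta_{xy}|\le2W^{-\eps},\qquad|G(E+i\eta)_{xy}|\le4\eta_1/\eta .
\]
\end{enumerate}
\end{corollary}

\begin{proof}
1. Complete $H_{BB}$ to a periodic matrix $\widehat H$ by independent corner entries, and put $\phi_x=(\widehat H-z_1)^{-1}e_x$. Theorem \ref{thm:er} applies with $\ell_\eta=W^{2-3\eps}$ and $\ell_\eta\eta_1=W^{3\eps}$. It gives the first bound in (i). It also shows that $\phi_x$ is smaller than any power of $W^{-1}$ within distance $L$ of the ends of $B$. Only these coordinates enter $(H-z_1)\phi_x-e_x$, and with overwhelming probability the entries multiplying them are at most $1$ in size.

\noindent 2. By (i), $\|G(z_1)e_x-\phi_x\|\le W^{-D}/\eta_1$ for $x\in\Lambda^\circ$. This gives the first bound in (ii), and hence $\|G(z_1)e_x\|^2\le2/\eta_1$. For $z=E+i\eta$ we have $\|G(z)e_x\|\le(\eta_1/\eta)\|G(z_1)e_x\|$. The resolvent identity now gives $|G(z)_{xy}-G(z_1)_{xy}|\le2\eta_1/\eta$.
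\end{proof}

\subsection{Comparison with a Gaussian mixture}

Let $\tH_\Lambda$ be the matrix \eqref{eq:model} with density $\trho$ on $\Lambda^\circ\times\Lambda^\circ$ and density $\rho$ elsewhere. We compare it with $H_\Lambda$ by Lindeberg's method, as in \cite{tv,eyy}.

\begin{prop}\label{prop:compare}
For each $D>0$ there is a Gaussian mixture $\trho$, depending only on $\rho$ and $D$, with the following property. Fix real numbers $\beta_1,\dots,\beta_{j_0}$. Let $\Lambda$ be short, and let $\Re w_j\in\cK$ and $W^{-9/4}\le\Im w_j\le\eta_1$. If
\[
\Phi=|G(w_1)_{xy}|^2\quad(x,y\in\Lambda)\qquad\text{or}\qquad\Phi=\exp\Big(i\sum_j\beta_j\Im w_j\,\Im\tr G(w_j)\Big),
\]
then $|\E\Phi(H_\Lambda)-\E\Phi(\tH_\Lambda)|\le CW^{-D}$.
\end{prop}

\begin{proof}
1. Choose an integer $k\ge8(D+13)$. By Lemma \ref{lem:moments}, there is a Gaussian mixture with the same first $k$ moments as $\rho$. Put $\kappa=W^{1/3}$ and
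\[
\Psi=\sum_j\sum_{a,b\in\Lambda^\circ}|G(w_j)_{ab}/\kappa|^{200}.
\]
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $\eta_1/\Im w_j\le W^{0.31}$, Corollary \ref{cor:local}(ii) shows that $\Psi(H_\Lambda)\le1$ with overwhelming probability.

\noindent 2. Let $\partial$ be the derivative with respect to one entry $H_{a'b'}=H_{b'a'}$ with $a',b'\in\Lambda^\circ$. The following bounds are deterministic and hold on $\{\Psi\le2\}$. There $|G_{ab}|\le2\kappa$, and so $|\partial^rG_{ab}|\le C_r\kappa^{r+1}$, for $a,b\in\Lambda^\circ$. By H\"older's inequality,
\[
|\partial^r\Psi|\le C_r\kappa^r\sum_{j,a,b}|G(w_j)_{ab}/\kappa|^{(200-r)_+}\le C_r\big(\kappa|\Lambda|^{1/100}\big)^r\le C_rW^{3r/8}.
\]
Moreover $|\partial^r\Phi|\le C_rW^9\kappa^r$. For the first $\Phi$, each term of $\partial^r\Phi$ has at most four factors with an index outside $\Lambda^\circ$, and each is at most $W^{9/4}$. For the second, use $\Im w\,|(G(w)^2)_{ab}|\le(\Im G_{aa}\Im G_{bb})^{1/2}\le2\kappa$. Consequently, for every real symmetric matrix,
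\[
|\partial^{k+1}(\vartheta(\Psi)\Phi)|\le CW^{9+3(k+1)/8}.
\]

\noindent 3. Replace the at most $W^4$ variables one at a time, expanding to order $k$ in the variable being replaced. The expectation of $\vartheta(\Psi)\Phi$ changes in total by at most $CW^{13-(k+1)/8}$. The same argument with $\Phi=1$ gives $\E\{1-\vartheta(\Psi(\tH_\Lambda))\}\le CW^{4-(k+1)/8}$. Since $|\Phi|\le W^{9/2}$, the cutoff can be removed on both sides.
\end{proof}

\section{A fractional moment bound without a polynomial prefactor}\label{sec:fm}

Let $H$ be of the form \eqref{eq:model} on $\{1,\dots,n\}$, with independent variables that have bounded densities and finite variances. Let $1\le a<b\le n-L$, and suppose that the variables with both indices in $(a,b]$ have the density $\trho$ of a Gaussian mixture. Fix $E\in[-2,2]$ and put
\[
M=H-E,\qquad\cI=\{1,\dots,b\},\qquad J=\{b+1,\dots,b+L\},\qquad T=-M_{\cI\cI}^{-1}M_{\cI J}.
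\]
Thus $T$ maps boundary data on $J$ to the solution of $M\chi=0$ in $\cI$. By \eqref{eq:apriori}, $\E\|T\|^{1/2}<\infty$. Let $\cD$ be the $\sigma$-algebra generated by $M_{J\cI}T$ and the entries with both indices larger than $b$. By the Schur complement formula, the block of $M^{-1}$ on $\{x>b\}$ is $\cD$-measurable. This remains true if a deterministic complex potential supported in $\{x>b\}$ is added to $M$.

\begin{theorem}\label{thm:fm}
There are $C,c>0$, depending only on $\trho$, such that for every nonempty $A\subset\{1,\dots,a\}$ and every $\cD$-measurable random vector $u\in\R^J$,
\[
\E\{\|P_ATu\|^{1/4}\}\le Ce^{-c(b-a)/W^2}\,\big(\E\{\|P_ATu\|^{1/2}\}\big)^{1/2}.
\]
\end{theorem}

\subsection{A change of variables}

Until section \ref{subsec:fmproof}, the vector $u$ is deterministic and has no zero coordinate. Let $\chi$ equal $Tu$ on $\cI$, $u$ on $J$, and zero elsewhere. Then
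\begin{equation}\label{eq:sol}
(M\chi)_x=0\qquad(x\le b).
\end{equation}
Each $\chi_x$, $x\le b$, is a rational function of the entries that is nonzero for a generic tridiagonal matrix. So it is almost surely nonzero. Write $\chi_{\le y}$, $\chi_{<y}$, $\chi_{\ge y}$ for the truncations of $\chi$. For $x\le b$ and $y\le b+L$, define
\[
f_y=\frac{\chi_{\le y}}{\chi_y},\qquad r_y=\frac{\chi_{y-1}}{\chi_y},\qquad K_{xy}=\langle f_x,Mf_y\rangle,
\]
with $f_0=0$ and $r_1=0$. Put $t_y=\log|r_y|$ for $y\ge2$. By \eqref{eq:sol}, $K_{xy}=0$ when $y\ge x+L$. Since $e_y=f_y-r_yf_{y-1}$,
\begin{equation}\label{eq:MK}
M_{xy}=K_{xy}-r_xK_{x-1,y}-r_yK_{x,y-1}+r_xr_yK_{x-1,y-1}.
\end{equation}

\begin{lemma}\label{lem:coord}
Outside a null set, the entries $M_{xy}$ with $x\le b$ and $x\le y\le x+L$ are parametrized bijectively by
\[
K_{xy}\quad(x\le b,\ x\le y<x+L)\qquad\text{and}\qquad r_y\quad(2\le y\le b+1),
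\]
subject only to $\det K_{\cI\cI}\ne0$ and $r_y\ne0$. For each choice of the signs of the $r_y$, Lebesgue measure becomes
\begin{equation}\label{eq:jac}
|\det K_{\cI\cI}|\Big(\prod_{x\le b}\ \prod_{y=x+1}^{x+L}|r_y|\Big)\,dK\prod_{y=2}^{b+1}dt_y .
\end{equation}
The matrix $M_{J\cI}T$ is a function of $K$ and $(r_y)_{y\in J}$.
\end{lemma}

\begin{proof}
1. Fix the off-diagonal entries. By \eqref{eq:sol}, the diagonal entries and $\chi|_\cI$ determine each other, provided $\det M_{\cI\cI}\ne0$ and no $\chi_x$ vanishes. Differentiation gives $\chi_x\,dM_{xx}=-(M_{\cI\cI}\,d\chi)_x$. Hence
\[
\prod_{x\le b}dM_{xx}=|\det M_{\cI\cI}|\prod_{x\le b}\frac{d\chi_x}{|\chi_x|}=|\det M_{\cI\cI}|\prod_{y=2}^{b+1}dt_y .
\]
The change of basis from $(e_x)_{x\le b}$ to $(f_x)_{x\le b}$ is unitriangular, so $\det M_{\cI\cI}=\det K_{\cI\cI}$.

\noindent 2. Now fix $r$. For $x<y\le x+L$, formula \eqref{eq:MK} expresses $M_{xy}$ as $-r_yK_{x,y-1}$ plus a combination of entries of $K$ that are farther from the diagonal. So the linear map from $K$ to the off-diagonal entries is triangular, with diagonal coefficients $-r_y$. This proves bijectivity and \eqref{eq:jac}.

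\noindent 3. For $y\in J$, let $k_y\in\R^\cI$ have the coordinates $\langle f_x,Me_y\rangle=K_{xy}-r_yK_{x,y-1}$. Then $(M_{J\cI}T)_{yy'}=-\langle k_y,K_{\cI\cI}^{-1}k_{y'}\rangle$.
\end{proof}

Choose $\lfloor(b-a)/6L\rfloor$ disjoint intervals of $6L$ sites in $(a,b]$. Let the \emph{window} $Q_j$ consist of the middle $4L$ sites of the $j$th interval. Let $\cF$ be generated by $K$, the signs of all $r_y$, the $t_y$ outside the windows, and the entries with both indices larger than $b$. By Lemma \ref{lem:coord}, $\cD\subset\cF$ up to null sets.

In \eqref{eq:MK}, the entry $M_{xy}$ depends on $t$ only through $t_x$ and $t_y$. Therefore the vectors $t|_{Q_j}$ are independent given $\cF$. In a window $Q$, the conditional density on $\R^Q$ is
\begin{equation}\label{eq:cond}
p(t)=\text{const}\cdot\exp\Big(L\sum_{y\in Q}t_y\Big)\prod\trho(v_{xy}(t)).
\end{equation}
The product is over the pairs $x\le y\le x+L$ with $x\in Q$ or $y\in Q$.

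\subsection{The gain from one window}

Let $\Sigma$ be the symmetric $Q\times Q$ matrix with entries $(1+\delta_{xy})\widetilde\sigma(v_{xy})$ inside the band and zero outside. The variables $v_{xy}$ and $\widetilde\sigma(v_{xy})$ are centered and subgaussian. By the standard norm bound for matrices with such entries, there is $C_0$ for which
\[
\cG=\{\|MP_Q\|\le C_0,\ \|\Sigma\|\le C_0\sqrt W\}
\]
has probability at least $\frac12$. This event involves only the variables in \eqref{eq:cond}, and it does not depend on $u$.

\begin{lemma}\label{lem:window}
Let $Z_Q=\exp(\frac14\sum_{y\in Q}t_y)$. Then
\[
\E\{Z_Q\mid\cF\}^2\le\Big(1-\frac cW\P\{\cG\mid\cF\}\Big)\E\{Z_Q^2\mid\cF\}.
\]
\end{lemma}

\begin{proof}
1. We condition on $\cF$ throughout. Put $\phi=\chi/\|P_Q\chi\|$ and $\alpha_y=\phi_y^2$ for $y\in Q$, so that $\sum_y\alpha_y=1$. Let $h=1/(8\sqrt W)$ and define $\cT_\pm:\R^Q\to\R^Q$ by
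\[
(\cT_\pm t)_y=t_y+\log(1\pm h\alpha_y(t)).
\]
Up to a term independent of $y$, we have $\log|\chi_y|=\sum_{w\in Q,\,w>y}t_w$. Hence
\[
\frac{\partial\alpha_y}{\partial t_w}=2\alpha_y\Big(1_{w>y}-\sum_{y'<w}\alpha_{y'}\Big),\qquad\Big|\frac{\partial\alpha_y}{\partial t_w}\Big|\le2\alpha_y .
\]
So both the $\ell^1$ operator norm and the absolute value of the trace of $D\cT_\pm-1$ are at most $4h\le\frac12$. It follows that $\cT_\pm$ are diffeomorphisms, and that
\begin{equation}\label{eq:det}
\log\det D\cT_\pm\ge-4h-4L(4h)^2\ge-1 .
\end{equation}

\noindent 2. The maps $\cT_\pm$ replace $r_y$ by $r_y(1\pm h\alpha_y)$. By \eqref{eq:MK}, the new matrix has the entries $\langle e^\pm_x,Me^\pm_y\rangle$, where $e_y^\pm=e_y\mp h\phi_y\phi_{<y}$ for $y\in Q$ and $e_y^\pm=e_y$ otherwise. With $g^y=M\phi_{<y}$, it equals
\begin{equation}\label{eq:Mpm}
M^\pm=M\mp h(X+X^T)+h^2Y,
\end{equation}
where
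\[
X=\sum_{y\in Q}\phi_y\,g^ye_y^T,\qquad Y=\sum_{x,y\in Q}\phi_x\phi_y\langle\phi_{<x},g^y\rangle\,e_xe_y^T .
\]

\noindent 3. We have no control of $\phi$ outside $Q$, so we express $X$ and $Y$ through $P_Q\phi$. By \eqref{eq:sol}, $g^y$ is supported in $[y-L,y+L-1]$, and there it also equals $-M\phi_{\ge y}$. Moreover $\langle\phi,g^y\rangle=\langle M\phi,\phi_{<y}\rangle=0$. Let $Q_1$ and $Q_2$ be the left and right halves of $Q$, and let $x\in Q$.
\begin{itemize}
\item If $y\in Q_2$, then $g^y$ is a restriction of $MP_Q\phi_{<y}$ and vanishes to the left of $Q$. So $\langle\phi_{<x},g^y\rangle=\langle P_Q\phi_{<x},g^y\rangle$.
\item If $y\in Q_1$, then $g^y$ is a restriction of $-MP_Q\phi_{\ge y}$ and vanishes to the right of $Q$. So $\langle\phi_{<x},g^y\rangle=-\langle P_Q\phi_{\ge x},g^y\rangle$.
\end{itemize}
On $\cG$, this gives $\|g^y\|\le C_0$, and hence $\|X\|_{\rm HS}\le C_0$. It also gives
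\[
Y=U_2^TXP_{Q_2}-U_1^TXP_{Q_1},
\]
where $U_2$ and $U_1$ have the columns $\phi_xP_Q\phi_{<x}$ and $\phi_xP_Q\phi_{\ge x}$, $x\in Q$. Both have Hilbert--Schmidt norm at most $1$. So the trace norm of $Y$ is at most $2C_0$.

\noindent 4. Let $v^\pm_{xy}$ be the variables of $M^\pm$. On $\cG$, step 3 and \eqref{eq:Mpm} give
\begin{gather*}
\sum_{x\le y}(v_{xy}^\pm-v_{xy})^2\le CWh^2\le C,\\
\Big|\sum_{x\le y}\widetilde\sigma(v_{xy})(v^+_{xy}+v^-_{xy}-2v_{xy})\Big|=h^2\sqrt W\,|\tr\Sigma Y|\le C .
\end{gather*}
Also $\prod_y(1-h^2\alpha_y^2)^L\ge(1-h^2)^L\ge\frac12$. Put $p_\pm=(p\circ\cT_\pm)\det D\cT_\pm$. From \eqref{eq:convex}, \eqref{eq:cond}, and \eqref{eq:det}, we obtain $p_+p_-\ge c^2p^2$ on $\cG$. Thus $\cG=\cG_+\cup\cG_-$, where $\cG_\pm=\cG\cap\{p_\pm\ge cp\}$.

\noindent 5. We may assume $\int Z_Q^2\,p<\infty$. Let $f=Z_Q/\int Z_Q\,p$. A change of variables gives
\[
2\int(f-1)^2p\ge\int_{\cG_\pm}\big[(f-1)^2+c(f\circ\cT_\pm-1)^2\big]p .
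\]
We have $|\log f\circ\cT_\pm-\log f|=\frac14|\sum_y\log(1\pm h\alpha_y)|\ge h/8$. So at each point one of $f$ and $f\circ\cT_\pm$ differs from $1$ by at least $h/32$. Adding the two signs, we get $\int f^2p\ge1+c'h^2\int_\cG p$. This proves the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:fm}}\label{subsec:fmproof}

For $x\le a$ we have $\chi_x=u_{b+1}\prod_{y=x+1}^{b+1}r_y$. Thus $Z_u=\|P_ATu\|^{1/4}$ is an $\cF$-measurable multiple of $\prod_jZ_{Q_j}$. Let $\cG_j$ be the event $\cG$ for the window $Q_j$, and put $\Xi=\prod_j(1-cW^{-1}1_{\cG_j})$. Lemma \ref{lem:window} and conditional independence give
\[
\E\{Z_u\mid\cF\}^2\le\E\{\Xi\mid\cF\}\,\E\{Z_u^2\mid\cF\}.
\]
Since $\cD\subset\cF$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:condD}
\E\{Z_u\mid\cD\}^2\le\E\{\Xi\mid\cD\}\,\E\{Z_u^2\mid\cD\}.
\end{equation}

Neither $\cD$ nor $\Xi$ depends on $u$. Use a regular conditional distribution given $\cD$. Almost surely, \eqref{eq:condD} holds for all rational $u$ without zero coordinates. It then holds for all $u$, by dominated convergence and $\E\|T\|^{1/2}<\infty$. So we may insert a $\cD$-measurable $u$, and we obtain $\E Z_u\le(\E\Xi)^{1/2}(\E Z_u^2)^{1/2}$. The events $\cG_j$ involve disjoint sets of variables. Therefore
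\[
\E\Xi\le(1-c/2W)^{\lfloor(b-a)/6L\rfloor},
\]
which completes the proof.\hfill$\square$

\section{A localization bound for general densities}\label{sec:loc}

We transfer the decay from $\trho$ to $\rho$ on one length scale, and then iterate in the manner of the finite-volume criteria of \cite{asfh}. From now on $s=1/260$.

\subsection{The initial scale}

\begin{lemma}\label{lem:initial}
There is $C_1$ with the following property. Let $B$ be an interval of $n_0=\lceil C_1W^2\log W\rceil$ sites. Let $g(z)$ be the block of $G_B(z)$ between the first $L$ and the last $L$ sites. Then $\E\|g(E)\|^s\le2W^{-8s}$ for $E\in\cK$.
\end{lemma}

\begin{proof}
1. Take $\trho$ from Proposition \ref{prop:compare} with $D=31$, and let $\widetilde G$ be the resolvent of $\tH_B$. Let $x$ be among the first $L$ sites and $y$ among the last $L$. Apply Theorem \ref{thm:fm} with $(a,b]=B^\circ$, $A=\{x\}$, and $u=P_J\widetilde G(E')e_y$. Together with \eqref{eq:apriori}, it gives
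\[
\E|\widetilde G(E')_{xy}|^{1/4}\le CW^{1/8}e^{-cn_0/W^2}\qquad(|E'|\le2).
\]
For other real $E'$, the bound $CW^{1/8}$ holds. Let $\eta=W^{-9/4}$ and $w_j=E+ij\eta$, $1\le j\le100$. By Lemma \ref{lem:harm}(i), the displayed bound holds at $w_j$, with a smaller $c$. Since $|\widetilde G(w_j)_{xy}|\le1/\eta$, we get $\E|\widetilde G(w_j)_{xy}|^2\le W^{-31}$ if $C_1$ is large. Proposition \ref{prop:compare} then gives $\E\|g(w_j)\|^2\le CW^{-29}$. So all $\|g(w_j)\|$ are at most $W^{-9}$, except with probability $CW^{-11}$.

\noindent 2. By Proposition \ref{prop:wegner}, the distance from $E$ to the spectrum of $H_B$ is at least $W^{-17/8}$, except with probability $CW^\eps n_0W^{-17/8}\le W^{-1/9}$. We use the identity
\[
\sum_{j=0}^{k}(-1)^j\binom kj\frac1{\lambda-ij\eta}=\frac{k!\,(-i\eta)^k}{\prod_{j=0}^k(\lambda-ij\eta)}
\]
with $k=100$. For real $\lambda$ with $|\lambda|\ge W^{-17/8}$, the right side is at most $W^{-10}$ in size. By the spectral theorem and step 1, $\P\{\|g(E)\|>W^{-8}\}\le W^{-1/10}$. The Cauchy--Schwarz inequality and \eqref{eq:block} now give
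\[
\E\|g(E)\|^s\le W^{-8s}+W^{-1/20}W^{5s}=2W^{-8s}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}}

1. Let $z=E\in\cK$ and $x\le y$. If $y-x\le3(n_0+L)$, the claim follows from \eqref{eq:block} when $c$ is small. Otherwise, place consecutive intervals $J_0,B_1,J_1,\dots,B_k,J_k$ to the right of $x$, with $|J_j|=L$, $|B_j|=n_0$, and $y=\max J_k$. Choose $k$ maximal, so that $k\ge(y-x)/(n_0+L)-2$.

For $j<k$, let $G_j$ be the resolvent of the part of $\Lambda$ strictly to the left of $J_{j+1}$. Let $G_k=G_\Lambda$. Two applications of the resolvent identity give
\[
(G_j)_{xJ_j}=(G_{j-1})_{xJ_{j-1}}\,R_j\,(G_j)_{J_jJ_j},\qquad R_j=H_{J_{j-1}B_j}G_{B_j}H_{B_jJ_j}.
\]
The $R_j$ are independent and contain no diagonal entry from any $J_i$. The three factors of $R_j$ are independent, and only the block $g$ of $G_{B_j}$ contributes. Each outer factor has mean squared norm at most $W$. So Lemma \ref{lem:initial} gives $\E\|R_j\|^s\le2W^{-7s}$.

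The resolvent $G_{j-1}$ does not involve the diagonal entries in $J_j,\dots,J_k$. Average over the diagonal entries in $J_k$, then in $J_{k-1}$, and so on, ending with $J_0\cup\{x\}$. By \eqref{eq:block},
\[
\E|G_\Lambda(E)_{xy}|^s\le W^{5s(k+1)}(2W^{-7s})^k\le W^{5s-sk}\le We^{-c|x-y|/W^2}.
\]

\noindent 2. Apply step 1 on a slightly larger compact interval in $(-2,2)$. Its harmonic measure at the points $z$ of the theorem is bounded below. At all other real energies, $\E|G_\Lambda(E)_{xy}|^s\le W$. Lemma \ref{lem:harm}(i) completes the proof.\hfill$\square$

\medskip
We record a consequence. Let $\Lambda'\subset\Lambda$ be an interval, let $x\in\Lambda'$ be at distance at least $d\ge2L$ from its ends, and put $\Delta_x=G_\Lambda(z)_{xx}-G_{\Lambda'}(z)_{xx}$. Then
\[
\Delta_x=-\sum_{y\in\Lambda',\ y'\notin\Lambda'}G_{\Lambda'}(z)_{xy}H_{yy'}G_\Lambda(z)_{y'x},
\]
and the sum has at most $W^2$ nonzero terms. Use H\"older's inequality, with Theorem \ref{thm:loc} for the first factor and \eqref{eq:block} for the last. For $z$ as in Theorem \ref{thm:loc}, this gives
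\begin{equation}\label{eq:Delta}
\E|\Delta_x|^{s/3}\le CW^3e^{-cd/W^2}.
\end{equation}

\section{Convergence of the density of states function}\label{sec:dos}

We prove Theorem \ref{thm:dos}, first for short and then for long intervals.

\subsection{Short intervals}

Let $\psi_j$ be the normalized eigenvectors of $H_\Lambda$; the spectrum is almost surely simple. Let $\cK'\subset(-2,2)$ be a compact interval containing $\cK$ in its interior.

\begin{lemma}\label{lem:flat}
Let $\Lambda$ be short. Let $\nu$ be as in Lemma \ref{lem:shift} for $H_\Lambda$, with $\theta_j\le\|P_{\Lambda^\circ}\psi_j\|^2$. Then
\[
|\nu(E)-\nu(E')|\le|\Lambda|W^{-1/3}(1+|E-E'|/\eta_1)\qquad(E,E'\in\cK').
\]
\end{lemma}

\begin{proof}
Let $E\in I\subset\cK'$ with $|I|\le\eta_1$. By Corollary \ref{cor:local}(ii), with overwhelming probability,
\[
\sum_j\theta_j1_I(E_j)\le2\eta_1\sum_{x\in\Lambda^\circ}\Im G_\Lambda(E+i\eta_1)_{xx}\le4|\Lambda|\eta_1 .
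\]
The left side never exceeds $|\Lambda|$. By \eqref{eq:osc} and \eqref{eq:score}, the oscillation of $\nu$ on $I$ is at most $C\sqrt W|\Lambda|\eta_1|\Lambda|^{1/2+\eps}\le|\Lambda|W^{-1/3}$. Now cover the interval between $E$ and $E'$ by such intervals $I$.
\end{proof}

Take $\theta_j=\|P_{\Lambda^\circ}\psi_j\|^2$. By Proposition \ref{prop:wegner}, $\nu\le CW^\eps|\Lambda|$ everywhere, and
\begin{equation}\label{eq:layer}
0\le|\Lambda|n_\Lambda-\nu\le CW^\eps\ell\le CW^{-\eps}|\Lambda|.
\end{equation}
For $E\in\cK$ and $z_1=E+i\eta_1$, Corollary \ref{cor:local}(ii) gives
\[
\int\nu\,d\pi_{z_1}=\frac1\pi\sum_{x\in\Lambda^\circ}\E\Im G_\Lambda(z_1)_{xx}=|\Lambda|\big(\nsc(E)+O(W^{-\eps})\big).
\]
By Lemma \ref{lem:flat} and $\pi_{z_1}(\R\setminus\cK')\le C\eta_1$, the left side differs from $\nu(E)$ by at most $C|\Lambda|(W^{-1/3}\log W+W^\eps\eta_1)$. Hence $|n_\Lambda(E)-\nsc(E)|\le CW^{-\eps}$ for short $\Lambda$.

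\subsection{Long intervals}

Partition $\Lambda$ into intervals $\Lambda_p$ with lengths between $W^{2+2\eps}$ and $3W^{2+2\eps}$. These are short. Let $d=W^{2+\eps/2}$, and let $x\in\Lambda_p$ be at distance at least $d$ from the ends of $\Lambda_p$. As in \cite{dkm,bh}, we pass from a fractional moment to an expectation by averaging over $v_{xx}$.

For $\Re z\in\cK$ and $0<\Im z\le1$, the Schur formula gives
\[
G_\Lambda(z)_{xx}=(H_{xx}-w)^{-1},\qquad G_{\Lambda_p}(z)_{xx}=(H_{xx}-w')^{-1},
\]
with $w,w'\in\C^+$ independent of $v_{xx}$. Thus $w-w'=\Delta_x(H_{xx}-w)(H_{xx}-w')$. By \eqref{eq:apriori}, applied to the minors, the last two factors have moments of order $\frac12$ at most $CW^3$. H\"older's inequality and \eqref{eq:Delta} give $\E|w-w'|^{s/9}\le W^Ce^{-cd/W^2}$.

The average of $\Im(H_{xx}-w)^{-1}$ over $v_{xx}$ equals $\pi\sqrt W\rho^*(\sqrt Ww)$, where
\[
\rho^*(w)=\int\rho(\Re w+t\Im w)\,d\pi_i(t).
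\]
Like $\rho$, this function is bounded and $\frac13$-H\"older continuous. So it is also H\"older continuous with exponent $s/9$. Therefore $|\E\Im\Delta_x|\le W^Ce^{-cW^{\eps/2}}$, uniformly in $\Im z$.

By Proposition \ref{prop:wegner}, the other sites of $\Lambda_p$ contribute at most $CW^\eps d\le CW^{-\eps/2}|\Lambda_p|$ to $\E\Im\tr G_\Lambda(z)$ and to $\E\Im\tr G_{\Lambda_p}(z)$. Letting $\Im z\downarrow0$, we find
\[
\Big|n_\Lambda(E)-\sum_p\frac{|\Lambda_p|}{|\Lambda|}n_{\Lambda_p}(E)\Big|\le CW^{-\eps/2}.
\]
With the result for short intervals, this proves Theorem \ref{thm:dos}.\hfill$\square$

\section{Local eigenvalue statistics for RBM of growing width}\label{sec:les}

We prove Theorem \ref{thm:main} for any sequence of intervals $\Lambda$ of size $n$ with $W\to\infty$ and $n/W^2\to\infty$. It suffices to treat subsequences on which $\Lambda$ is always short or always long. Choose $\cK$ with $E_0$ in its interior.

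For $\Lambda'\subset\Lambda$, let $\xi_{\Lambda'}=\sum_j\delta_{n(E_j-E_0)}$, where the $E_j$ are the eigenvalues of $H_{\Lambda'}$. The scaling is the same for all $\Lambda'$. For $\varphi_w(\lambda)=\Im(\lambda-w)^{-1}$, we have
\[
\xi_{\Lambda'}(\varphi_w)=n^{-1}\Im\tr G_{\Lambda'}(E_0+w/n).
\]
Let $\mathcal A$ be the real span of the $\varphi_w$ with $w\in\C^+$ having rational coordinates. It is dense in $L^1(\R)$.

\subsection{Reduction to an array of independent processes}

\begin{lemma}\label{lem:array}
Let $\Lambda_p$ be disjoint intervals with $|\Lambda_p|\ge W^2$, $\max_p|\Lambda_p|=o(n)$, and $\sum_p|\Lambda_p|=(1-o(1))n$. Let $\xi_p$ be the processes, scaled as above, of independent matrices \eqref{eq:model} on the $\Lambda_p$, with one fixed density satisfying Assumption A. Put $\zeta=\sum_p\xi_p$, and suppose that
\begin{enumerate}
\item[(a)] $\E e^{i\xi_\Lambda(g)}-\E e^{i\zeta(g)}\to0$ for every $g\in\mathcal A$;
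\item[(b)] $\sum_p\E\{\xi_p(I)1_{\xi_p(I)\ge2}\}\to0$ for every bounded interval $I$.
\end{enumerate}
Then $\xi_\Lambda$ converges to the Poisson process with intensity $\nsc(E_0)\,d\lambda$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:dos} and (b), for every finite union $I$ of bounded intervals,
\[
\max_p\P\{\xi_p(I)\ge1\}\to0,\qquad\sum_p\P\{\xi_p(I)\ge2\}\to0,
\]
and $\sum_p\P\{\xi_p(I)\ge1\}\to\nsc(E_0)|I|$. These conditions imply that $\zeta$ converges to the stated Poisson process \cite[Section 11.2]{dvj}.

Let $f\in C_c(\R)$ and $g\in\mathcal A$. By Theorem \ref{thm:dos}, the intensities of $\xi_\Lambda$ and $\zeta$ are at most $1$ on $|\lambda|\le cn$. Outside this set there are at most $n$ points, and $|f-g|\le Cn^{-2}$. Thus $\limsup\E\xi_\Lambda(|f-g|)\le\|f-g\|_1$, and likewise for $\zeta$. By density, (a) extends to $C_c(\R)$, which proves the lemma.
\end{proof}

\subsection{Cutting inside an absorbing layer}

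Let $\Lambda$ be short, and take $\trho$ from Proposition \ref{prop:compare} with $D=1$. Write $\widetilde\xi_{\Lambda'}$ for the process of the restriction of $\tH_\Lambda$ to $\Lambda'$. For any such restriction $H$ and any interval $A$, Proposition \ref{prop:wegner} and $W^\eps\ell\le W^2$ give
\begin{equation}\label{eq:wegner2}
\E\{\tr P_A\Im(H-i\Gamma-z)^{-1}\}\le C(|A|+W^2).
\end{equation}
By Fatou's lemma, this also holds for real $z$. Put $d=\lceil W\sqrt n\rceil$, so that $d/W^2\to\infty$ and $d/n\to0$.

\begin{prop}\label{prop:cut}
Let $\Lambda'\subset\Lambda$ be an interval with $[x_0-d,x_0+d]\subset\Lambda'\cap\Lambda^\circ$. Put $\Lambda_-=\Lambda'\cap(-\infty,x_0]$ and $\Lambda_+=\Lambda'\setminus\Lambda_-$. Then, for every $w\in\C^+$,
\[
\widetilde\xi_{\Lambda'}(\varphi_w)-\widetilde\xi_{\Lambda_-}(\varphi_w)-\widetilde\xi_{\Lambda_+}(\varphi_w)\to0\quad\text{in probability}.
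\]
\end{prop}

The idea is to add the potential $-i\eta_1$ near the cut. It is strong enough to hide the cut. It is also the average of real shifts with a Cauchy distribution (compare \cite{aw}), and these shifts are too small to change the law of the matrix appreciably.

\begin{proof}
Let $H$ be the restriction of $\tH_\Lambda$ to $\Lambda'$, and let $H'=H_-\oplus H_+$ be the direct sum of its restrictions to $\Lambda_\pm$. Put $B=[x_0-\ell,x_0+\ell]$, $A=\Lambda'\setminus[x_0-d,x_0+d]$, and
\[
F(z,t)=n^{-1}\tr P_A(H-z-tP_B)^{-1}.
\]
Define $F'$ in the same way from $H'$. The limits in steps 1--3 are uniform in $E\in\cK$.

\noindent 1. \emph{We show that $\Im F'(E,i\eta_1)\to0$ in probability.} By reflection, it suffices to treat $H_-$. Let $R_-=(H_--E-i\eta_1P_B)^{-1}$ and $X=\tr P_A\Im R_-$, with $A$ and $B$ intersected with $\Lambda_-$. Use the notation of section \ref{sec:fm}, with $\cI$ the part of $\Lambda_-$ to the left of $B$, and with $(a,b]$ the set of $d-\ell$ sites between $A$ and $B$.

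The matrix $\Im R_-$ is real, symmetric, and nonnegative. Its columns solve $(H_--E)\chi=0$ in $\cI$. Hence
\[
(\Im R_-)_{\cI\cI}=T\,\Omega\,T^T,\qquad\Omega=(\Im R_-)_{JJ},
\]
and $\Omega$ is $\cD$-measurable. Let $\gamma$ be an independent standard Gaussian vector, and put $u=\Omega^{1/2}\gamma$. Then $\E_\gamma\|P_ATu\|^2=X$ and $\E_\gamma\|P_ATu\|^4\le3X^2$. By the Paley--Zygmund inequality, $X^{1/8}\le C\,\E_\gamma\|P_ATu\|^{1/4}$. Apply Theorem \ref{thm:fm} for each $\gamma$, and then Jensen's inequality and \eqref{eq:wegner2}:
\[
\E(X/n)^{1/8}\le Ce^{-c(d-\ell)/W^2}(\E X/n)^{1/8}\le Ce^{-c(d-\ell)/W^2}\to0 .
\]

\noindent 2. \emph{We show that $F(E,i\eta_1)-F'(E,i\eta_1)\to0$ in probability.} Let $R=(H-E-i\eta_1P_B)^{-1}$, and define $R'$ likewise. By \eqref{eq:apriori} and Lemma \ref{lem:harm}(i) in the variable $t$, we have $\E\|R\|^{1/2}+\E\|R'\|^{1/2}\le Cn^2W^{1/4}$. So, with probability tending to one, $\|R\|,\|R'\|\le W^{10}$ and $\|H-H'\|\le W$.

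For $|x-x_0|\le L$, take $\phi_x$ from Corollary \ref{cor:local}(i) with $D=40$. It is supported in $B$, so $P_A\phi_x=0$ and $\|(H-E-i\eta_1P_B)\phi_x-e_x\|\le W^{-40}$. Hence $\|P_ARe_x\|\le W^{-30}$. These vectors $e_x$ span a space containing the range of $H'-H$. Therefore
\[
|F(E,i\eta_1)-F'(E,i\eta_1)|\le\|P_AR(H'-H)R'\|\le W^{-18}.
\]

\noindent 3. \emph{We remove the potential.} Put $\Theta(t)=e^{iF(E,t)}$ and $\Theta'(t)=e^{iF'(E,t)}$. By steps 1 and 2, in probability, $\Theta(i\eta_1)-\Theta'(i\eta_1)\to0$ and both moduli tend to $1$. Lemma \ref{lem:harm}(ii) gives
\[
\int\E|\Theta(t)-\Theta'(t)|\,d\pi_{i\eta_1}(t)\to0 .
\]
For real $t$, we have $|\Theta(t)-\Theta'(t)|=\Phi(H-tP_B)$, where $\Phi(H)=|\Theta(0)-\Theta'(0)|$. By \eqref{eq:shift} and \eqref{eq:score},
\[
|\E\Phi(H-tP_B)-\E\Phi(H)|\le\min\big(2,\,C|t|\sqrt{W\ell}\big).
\]
The $\pi_{i\eta_1}$-integral of the right side tends to zero, because $\eta_1\sqrt{W\ell}\to0$. Thus
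\begin{equation}\label{eq:real}
\E\big|e^{iF(E,0)}-e^{iF'(E,0)}\big|\to0 .
\end{equation}

\noindent 4. \emph{We pass to $z=E_0+w/n$.} By Lemma \ref{lem:harm}(ii), $e^{iF(z,0)}$ is the $\pi_w$-average of $e^{iF(E_0+\lambda/n,0)}$ over real $\lambda$, and likewise for $F'$. By dominated convergence, \eqref{eq:real} holds with $z$ in place of $E$. Taking moduli gives $e^{-\Im F(z,0)}-e^{-\Im F'(z,0)}\to0$ in probability. Both imaginary parts are nonnegative and have bounded means, by \eqref{eq:wegner2}. So their difference tends to zero in probability. Finally, by \eqref{eq:wegner2}, the sites outside $A$ contribute at most $Cd/n\to0$ in mean to each of the three terms in the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} for short intervals}\label{subsec:short}

Fix $k$. Cut $\Lambda$ at $k+1$ nearly equally spaced points, the outer two at distance $2d$ from the ends. The $k$ inner pieces $\Lambda_p$ lie in $\Lambda^\circ$, so they carry independent matrices with density $\trho$. By \eqref{eq:wegner2}, each outer piece contributes $O(d/n)$ in mean. Applying Proposition \ref{prop:cut} $k+1$ times gives
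\[
\widetilde\xi_\Lambda(\varphi_w)-\sum_{p=1}^k\widetilde\xi_{\Lambda_p}(\varphi_w)\to0\quad\text{in probability}.
\]
By a diagonal argument, this remains true for all rational $w$ if $k\to\infty$ slowly enough. We may also keep $|\Lambda_p|\ge W^2$.

Proposition \ref{prop:compare} gives $\E e^{i\xi_\Lambda(g)}-\E e^{i\widetilde\xi_\Lambda(g)}\to0$ for $g\in\mathcal A$. So condition (a) of Lemma \ref{lem:array} holds with $\xi_p=\widetilde\xi_{\Lambda_p}$. By the second line of \eqref{eq:minami}, the sum in (b) is at most $C|I|^2/k\to0$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:main} for long intervals}\label{subsec:long}

1. Passing to a subsequence, we may assume that always $n\le W^{10}$ or always $n>W^{10}$. Put $n_1=W^{2+2\eps}$ in the first case and $n_1=\sqrt n$ in the second. Partition $\Lambda$ into intervals $\Lambda_p$ with lengths in $[n_1,3n_1]$, and put $\xi_p=\xi_{\Lambda_p}$. Now let $d=W^2\log^2n$. In both cases $n_1/n\to0$ and $W^\eps d/n_1\to0$.

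Let $z=E_0+w/n$, so that $|\Delta_x|\le Cn$. By \eqref{eq:Delta}, $\E|\Delta_x|\le CnW^3e^{-c\log^2n}\to0$ for sites $x$ at distance at least $d$ from the ends of their interval. By Proposition \ref{prop:wegner}, the other sites contribute $O(W^\eps d/n_1)$. Hence $\E|\xi_\Lambda(\varphi_w)-\zeta(\varphi_w)|\to0$, which gives (a).

\noindent 2. If $n>W^{10}$, the first line of \eqref{eq:minami} bounds the sum in (b) by $CWn_1/n\to0$.

\noindent 3. Suppose $n\le W^{10}$. Let $\Lambda'$ be any choice of one of the $\Lambda_p$, and put $n'=|\Lambda'|$. Call an eigenvalue of $H_{\Lambda'}$ \emph{crowded} if another one lies within distance $|I|/n=o(1/n')$ of it.

The interval $\Lambda'$ is short and $n'/W^2\to\infty$, so section \ref{subsec:short} applies to it with its own scaling $n'$. Hence the number of eigenvalues in $I'=[E_0,E_0+1/n']$ converges in law to a Poisson variable of mean $\nsc(E_0)$. By Theorem \ref{thm:dos}, the means converge to the same value, so these counts are uniformly integrable. The limit process is simple, so the probability that $I'$ contains a crowded eigenvalue tends to zero. Thus the mean number of crowded eigenvalues in $I'$ is $o(1)$.

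Being crowded is invariant under $H\mapsto H-t$. Apply Lemma \ref{lem:flat} to $\Lambda'$ with $\theta_j=\|P_{(\Lambda')^\circ}\psi_j\|^2\,1_{E_j\text{ crowded}}$. The average of $\nu$ over $I'$ is $o(n')$. By the lemma, $\nu=o(n')$ uniformly on $E_0+I/n$. The weight outside $(\Lambda')^\circ$ is controlled by \eqref{eq:layer}. If $\xi_{\Lambda'}(I)\ge2$, then every eigenvalue in $E_0+I/n$ is crowded. Therefore
\[
\E\{\xi_{\Lambda'}(I)1_{\xi_{\Lambda'}(I)\ge2}\}\le\big(o(n')+CW^{-\eps}n'\big)|I|/n .
\]
The choice of $\Lambda'$ was arbitrary, so this bound is uniform in $p$. Summing over $p$ gives (b), and Lemma \ref{lem:array} completes the proof.\hfill$\square$

\subsection{Periodic boundary conditions}\label{subsec:periodic}

On a circle $\Lambda$, put $\Lambda^\circ=\Lambda$ and read arcs for intervals. The proofs in sections \ref{sec:fund}, \ref{sec:dos}, and \ref{subsec:long} are unchanged, because \eqref{eq:Delta} uses decay only for the resolvent of the smaller interval. In section \ref{subsec:short}, one more cut is needed to open the circle. Steps 2--4 of Proposition \ref{prop:cut} apply to this cut as written.

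In step 1, the opened matrix $H'$ now has one half of $B$ at each end. Give the two halves separate parameters $t_-$ and $t_+$, and write $\Theta'(t_-,t_+)=e^{iF'}$. For each real $t_+$, step 1 gives $\E\{1-|\Theta'(i\eta_1,t_+)|^2\}\to0$, uniformly in $t_+$. The same holds with the roles exchanged. Let $t_\pm$ be independent with law $\pi_{i\eta_1}$. By Lemma \ref{lem:harm}(ii) and the Efron--Stein inequality,
\[
1-|\Theta'(i\eta_1,i\eta_1)|^2\le\int\big(2-|\Theta'(i\eta_1,t)|^2-|\Theta'(t,i\eta_1)|^2\big)\,d\pi_{i\eta_1}(t).
\]
Hence $\Im F'(E,i\eta_1)\to0$ in probability, as required. So Theorems \ref{thm:main} and \ref{thm:dos} hold on the circle.

\appendix
\section{Two basic lemmas}

\begin{lemma}\label{lem:harm}
Let $z\in\C^+$.
\begin{enumerate}
\item[(i)] Let $R$ be a random rational function without poles in $\C^+$, and let $q>0$. If $\E|R(t)|^q\le\beta(t)$ for real $t$, with $\log\beta$ bounded, then $\E|R(z)|^q\le\exp\int\log\beta\,d\pi_z$.
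\item[(ii)] Let $F$ be rational, real on $\R$, and analytic with $\Im F\ge0$ on $\C^+$. Then $\Theta=e^{iF}$ satisfies
\[
\int\Theta\,d\pi_z=\Theta(z),\qquad\int|\Theta-\Theta(z)|^2\,d\pi_z=1-|\Theta(z)|^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\int\log|t-w|\,d\pi_z(t)\ge\log|z-w|$, with equality for $w\notin\C^+$. Factoring $R$ gives $\log|R(z)|\le\int\log|R|\,d\pi_z$. Now (i) follows from Jensen's inequality applied to $|R|^q/\beta$. In (ii), $\Theta$ is bounded and analytic in $\C^+$, and has modulus one almost everywhere on $\R$. Both identities follow from the Poisson formula.
\end{proof}

\begin{lemma}\label{lem:moments}
For every $k\ge2$ there is a Gaussian mixture whose first $k$ moments equal those of $\rho$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the convex hull of $\{(v,\dots,v^k):v\in\R\}$. This is the set of moment vectors of finitely supported probability measures. The moment vector of $\rho$ lies in the interior of $\mathcal C$. Otherwise a supporting hyperplane would give a nonzero polynomial $P\ge0$ with $\int P\rho=0$. Convolution with a centered Gaussian of variance $\tau$ acts on moment vectors by an invertible affine map, which tends to the identity as $\tau\to0$. So for small $\tau$, the preimage of the moment vector of $\rho$ lies in $\mathcal C$.
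\end{proof}

\begin{thebibliography}{99}

\bibitem{am} M.~Aizenman, S.~Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} \textbf{157} (1993).

\bibitem{asfh} M.~Aizenman, J.~Schenker, R.~Friedrich, D.~Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, \emph{Comm. Math. Phys.} \textbf{224} (2001).

\bibitem{aw} M.~Aizenman, S.~Warzel, On the ubiquity of the Cauchy distribution in spectral problems, \emph{Probab. Theory Related Fields} \textbf{163} (2015).

\bibitem{bh} B.~Brodie, P.~D.~Hislop, The density of states and local eigenvalue statistics for random band matrices of fixed width, \emph{J. Spectr. Theory} \textbf{12} (2022); arXiv:2008.13167.

\bibitem{cmi} G.~Casati, L.~Molinari, F.~Izrailev, Scaling properties of band random matrices, \emph{Phys. Rev. Lett.} \textbf{64} (1990).

\bibitem{cs} N.~Chen, C.~K.~Smart, Random band matrix localization by scalar fluctuations, arXiv:2206.06439.

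\bibitem{cpss} G.~Cipolloni, R.~Peled, J.~Schenker, J.~Shapiro, Dynamical localization for random band matrices up to $W\ll N^{1/4}$, \emph{Comm. Math. Phys.} \textbf{405} (2024).

\bibitem{dvj} D.~J.~Daley, D.~Vere-Jones, \emph{An Introduction to the Theory of Point Processes}, Vol.~II, 2nd ed., Springer, 2008.

\bibitem{dkm} D.~R.~Dolai, M.~Krishna, A.~Mallick, Regularity of the density of states of random Schr\"odinger operators, \emph{Comm. Math. Phys.} \textbf{378} (2020).

\bibitem{drogin} R.~Drogin, Localization of one-dimensional random band matrices, arXiv:2508.05802.

\bibitem{er} L.~Erd\H os, V.~Riabov, The zigzag strategy for random band matrices, arXiv:2506.06441.

\bibitem{esy} L.~Erd\H os, B.~Schlein, H.-T.~Yau, Wegner estimate and level repulsion for Wigner random matrices, \emph{Int. Math. Res. Not.} (2010).

\bibitem{eyy} L.~Erd\H os, H.-T.~Yau, J.~Yin, Bulk universality for generalized Wigner matrices, \emph{Probab. Theory Related Fields} \textbf{154} (2012).

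\bibitem{fz} J.~Fan, G.~Zou, Poisson statistics of one-dimensional random band matrices, arXiv:2609.23389.

\bibitem{fm} Y.~V.~Fyodorov, A.~D.~Mirlin, Scaling properties of localization in random band matrices: a $\sigma$-model approach, \emph{Phys. Rev. Lett.} \textbf{67} (1991).

\bibitem{gr} P.~Ghosal, G.~Remy, Quantum unique ergodicity and the critical crossover for 1-d Gaussian band matrices, arXiv:2611.15085.

\bibitem{hk} P.~D.~Hislop, M.~Krishna, On the local eigenvalue statistics for random band matrices in the localization regime, \emph{J. Stat. Phys.} \textbf{187} (2022).

\bibitem{ks} H.~Kunz, B.~Souillard, Sur le spectre des op\'erateurs aux diff\'erences finies al\'eatoires, \emph{Comm. Math. Phys.} \textbf{78} (1980).

\bibitem{minami} N.~Minami, Local fluctuation of the spectrum of a multidimensional Anderson tight binding model, \emph{Comm. Math. Phys.} \textbf{177} (1996).

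\bibitem{psss} R.~Peled, J.~Schenker, M.~Shamis, S.~Sodin, On the Wegner orbital model, \emph{Int. Math. Res. Not.} (2019); arXiv:1608.02922.

\bibitem{rv} M.~Rudelson, R.~Vershynin, Small ball probabilities for linear images of high-dimensional distributions, \emph{Int. Math. Res. Not.} (2015).

\bibitem{schenker} J.~Schenker, Eigenvector localization for random band matrices with power law band width, \emph{Comm. Math. Phys.} \textbf{290} (2009).

\bibitem{tv} T.~Tao, V.~Vu, Random matrices: universality of local eigenvalue statistics, \emph{Acta Math.} \textbf{206} (2011).

\bibitem{yy} H.-T.~Yau, J.~Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.

\end{thebibliography}

\end{document}
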